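\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ex}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Uniform stability of normal bundles of canonical curves]{The normal bundle of a general canonical curve is uniformly stable, and remains stable in gonality \(5\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

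\begin{document}

\begin{abstract}
Let \(N_C\) be the normal bundle of a general canonical curve of genus \(g\geq 7\), in any characteristic. We show that \(N_C\) is stable by a margin that does not tend to zero: every proper subbundle has slope less than \(\mu(N_C)-\max\{0,\frac25-\frac7g\}\). The constant \(\frac25\) cannot be raised above \(\frac56\). We also show, for every \(g\geq 7\), that a general \(k\)-gonal canonical curve has stable normal bundle if and only if \(k\geq5\), and we find the proper subbundles of maximal slope when \(5\leq k\leq g/7\).
\end{abstract}
\maketitle

\section{Introduction}

We work over an algebraically closed field of any characteristic. Let \(C\subset\pp^{g-1}\) be a \defi{canonical curve}, that is, a smooth non-hyperelliptic curve of genus \(g\) embedded by its canonical bundle \(K\). Its normal bundle \(N_C\) has rank \(g-2\), and its \defi{slope}, the ratio of degree to rank, is
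\[\mu(N_C)=2g+4+\frac{6}{g-2}.\]
For \(g \geq 4\), define the \defi{gap} of \(C\) by
\[\delta(C)=\mu(N_C)-\max\{\mu(G) : 0\neq G\subsetneq N_C \text{ a subbundle}\}.\]
Thus \(N_C\) is \defi{semistable} when \(\delta(C)\geq0\), and \defi{stable} when \(\delta(C)>0\).

A conjecture of Aprodu, Farkas and Ortega \cite[Conjecture 0.4]{AFO} predicts that \(\delta(C)>0\) for a general curve of genus \(g\geq7\). They settled the case \(g=7\), and Bruns \cite{Bruns} settled \(g=8\). Coskun, Larson and Vogt \cite{CLV} proved that \(\delta(C)\geq0\) for a general curve of genus \(g\notin\{4,6\}\). This gives stability when \(g\equiv1,3\pmod 6\), because the rank and degree are then coprime. Their survey \cite{survey} lists the conjecture as open, and also asks which canonical curves have unstable normal bundle. Trigonal and tetragonal curves do, and their Harder--Narasimhan filtrations have been studied by Fontana \cite{Fon3,Fon4}.

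Stability by itself only gives a lower bound for \(\delta(C)\) of order \(1/g^2\). Our first result proves the conjecture with a bound of the correct order of magnitude.

\begin{thm}\label{thm:gap}
A general canonical curve \(C\) of genus \(g\geq7\) satisfies
\[\delta(C)>\max\left\{0,\ \frac25-\frac7g\right\}.\]
Every canonical curve of genus \(g\geq24\) satisfies \(\delta(C)<\frac56+\frac3g\).
\end{thm}

\begin{cor}
On a general canonical curve of genus \(g\geq70\), every proper subbundle of \(N_C\) has slope less than \(\mu(N_C)-\frac3{10}\).
\end{cor}

We do not determine the best asymptotic constant, which lies between \(\frac25\) and \(\frac56\). Our second result decides stability for a general curve of each gonality, and computes the gap exactly when the gonality is small compared to the genus.

\begin{thm}\label{thm:gonal}
Let \(C\) be a general \(k\)-gonal canonical curve of genus \(g\geq7\), where \(3\leq k\leq\lfloor\frac{g+3}2\rfloor\), and let \(A\) be its pencil of degree \(k\).
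\begin{enumerate}
\item The bundle \(N_C\) is stable if and only if \(k\geq5\).
\item If \(5\leq k\leq g/7\), then
\[\delta(C)=\frac{2k-12}{g-3}+\frac6{g-2},\]
and the proper subbundles of maximal slope are the kernels of the surjections \(N_C\to K\otimes A^{2}\).
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:low}
The ``only if'' in (1) is known \cite{AFO,Fon3,Fon4}. The divisors of \(|A|\) span linear spaces that sweep out a scroll. The normal bundle of \(C\) in this scroll has rank \(k-2\) and degree \(k(g+k-1)\). Its slope is \(3g+6\) for \(k=3\) and \(2g+6\) for \(k=4\), and both exceed \(\mu(N_C)\).
\end{rem}

The proofs specialize \(C\) to a smooth pentagonal curve, which is cut out by Pfaffians on a fourfold scroll \(X\). Wahl \cite{Wahl} used the same specialization to study the square of the ideal of a canonical curve. Our other main input is the Brill--Noether theory of general covers of \(\pp^1\), which we recall in \S\ref{sec:prelim}. It already suffices to control quotients of \(N_C\) of rank at most \(g/6\). In \S\ref{sec:spec}, we describe \(N_{C/X}\) in terms of the Pfaffians. Subbundles of \(N_C\) that meet \(N_{C/X}\) are bounded in \S\ref{sec:meet}, and the remaining ones in \S\ref{sec:miss}. The theorems are deduced in \S\ref{sec:proofs}. The theorem of \cite{CLV} is used only for \(g=7\).

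\section{Preliminaries}\label{sec:prelim}

\subsection{The twisted normal bundle}
Let \(C\) be any canonical curve and put \(N=N_C\otimes K^{-1}\). For a vector bundle \(Q\) on \(C\), write
\[\ex(Q)=\deg Q-6\rk Q.\]
This is additive in exact sequences, and \(\ex(N)=6\). Throughout the paper,
\[0\to G\to N\to Q\to0\]
denotes an exact sequence of vector bundles with \(r=\rk G\geq1\) and \(s=\rk Q\geq1\), so that \(r+s=g-2\). We have
\begin{equation}\label{eq:gap}
\mu(N)-\mu(G)=\frac{\ex(Q)-6}{r}+\frac6{g-2}=\frac1r\left(\ex(Q)-\frac{6s}{g-2}\right).
\end{equation}
Our task is therefore to bound \(\ex(Q)\) from below.

The dual \(N^\vee\) is the kernel of the evaluation map from \(H^0(K)\otimes\O_C\) to the first-order principal parts of \(K\). In terms of the diagonal \(\Delta\subset C\times C\), this says
\begin{equation}\label{eq:diag}
N^\vee=\operatorname{pr}_{1*}\bigl((\O_C\boxtimes K)(-2\Delta)\bigr).
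\end{equation}
The next lemma comes from projecting \(C\) from general points on it, as in \cite{EL}.

\begin{lem}\label{lem:det}
We have \(h^0(\det Q)\geq2s+1\).
\end{lem}
\begin{proof}
By \eqref{eq:diag}, restriction to \(C\times\{p\}\) defines a map \(N^\vee\to\O_C(-2p)\), which evaluates forms at \(p\). General points \(p_1,\dots,p_s\) impose independent conditions on a given \(s\)-dimensional space of forms. Hence \(Q^\vee\to\bigoplus\O_C(-2p_i)\) is generically an isomorphism, and \((\det Q)(-2\sum p_i)\) is effective.

It remains to see that \(h^0(B(-2p))=\max\{h^0(B)-2,0\}\) for every line bundle \(B\) and general \(p\). We may assume that \(B=\O_C(D)\), with \(D\) effective and \(h^0(B)\geq2\). If a power of a rational function lies in \(H^0(\O_C(D))\), then so does the function itself. So in any characteristic \(H^0(\O_C(D))\) contains a function \(u\) with \(du\neq0\). The sections \(1\) and \(u\) are independent on \(2p\) for general \(p\).
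\end{proof}

\subsection{General covers of the line}
The Hurwitz space of degree \(k\) genus \(g\) covers \(f\colon C\to\pp^1\) is irreducible. This was proved by Fulton \cite{Fulton} in characteristic \(0\) or greater than \(k\), and by Christ, He and Tyomkin \cite{CHT} in general. A \defi{general \(k\)-gonal curve} is the source of a general such cover, and we write \(A=f^*\O(1)\). For \(k=\lfloor\frac{g+3}2\rfloor\) it is a general curve of genus \(g\).

\begin{lem}\label{lem:specialize}
Fix \(g\geq7\) and \(s\). A lower bound for \(\ex(Q)\) that holds for all rank \(s\) quotients of \(N\) on a general pentagonal curve also holds on a general \(k\)-gonal curve, for each \(k\geq5\).
\end{lem}
\begin{proof}
A pentagonal curve is a limit of \(k\)-gonal curves: attach \(k-5\) rational tails mapping isomorphically to \(\pp^1\), and smooth the resulting cover. The existence of a subsheaf of \(N\) of given rank and degree is a closed condition, since relative Quot schemes are proper.
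\end{proof}

The following result is due to H.~Larson \cite{Larson} and to Cook-Powell and Jensen \cite{CPJ}. For small characteristics, see \cite[Remark 1]{LLV} together with \cite{CHT}.

\begin{thm}\label{thm:HBN}
If \(f\colon C\to\pp^1\) is a general cover of degree \(k\) and genus \(g\), then every line bundle \(B\) on \(C\) satisfies \(h^1(\End f_*B)\leq g\).
\end{thm}

\begin{lem}\label{lem:BN}
Let \(f\) be general of degree \(k\), and let \(B\) be a line bundle on \(C\).
\begin{enumerate}
\item If \(f_*B\) has a subsheaf \(W\) of rank \(m\geq1\) and degree \(w\), then
\[\deg B\geq\frac{kw+(m-1)(g+m)}m.\]
\item If \(h^0(B)\geq n\geq1\), then either \(\deg B\geq g+n-1\), or \(f_*B\) has a subsheaf of rank \(m\) and degree \(n-m\) for some \(1\leq m\leq\min\{n,k-1\}\).
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we may assume that \(W\) is saturated. Then \(W^\vee\otimes(f_*B/W)\) is a quotient of \(\End f_*B\). Since \(\deg f_*B=\deg B-g-k+1\), we get
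\[g\geq-\chi\bigl(W^\vee\otimes(f_*B/W)\bigr)=kw-m(\deg B-g-k+1)-m(k-m),\]
which rearranges to the claim. For (2), subtract points until \(h^0(B)=n\), and take the sum of the summands of \(f_*B\) of nonnegative degree. If it has rank \(k\), then \(B\) is nonspecial.
\end{proof}

\subsection{Sections of bundles on a pentagonal curve}
From here through \S\ref{sec:miss}, \(f\colon C\to\pp^1\) is a general cover of degree \(5\) and genus \(g\geq8\). Put
\[\beta(t)=\min\left\{4t,\ \frac{g+3t-3}2,\ \frac{2g+2t-4}3,\ \frac{3g+t-3}4\right\}.\]
For a line bundle \(B\) and an integer \(0\leq t\leq g\), Lemma~\ref{lem:BN} gives
\begin{equation}\label{eq:beta}
h^0(B)\geq t+1\quad\Longrightarrow\quad\deg B\geq t+\beta(t).
\end{equation}
The function \(\beta\) is increasing and concave, with \(\beta(0)=0\), \(\beta(1)=4\) and \(\beta(g-5)=g-2\). Hence
\begin{equation}\label{eq:cliff}
\beta(t)\geq t+3\qquad\text{for }1\leq t\leq g-5.
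\end{equation}
We also need a version of \eqref{eq:beta} in higher rank, proved by the usual filtration argument for Clifford-type bounds (compare \cite{PR}). Put
\[\psi(t)=\min\left\{2t,\ \frac{g-1-t}2\right\}.\]

\begin{lem}\label{lem:clifford}
Let \(R\) be a vector bundle of rank \(a\geq1\) on \(C\) with \(H^0(R^\vee)=0\). Suppose that \(R\) is generically generated by a subspace \(U\subset H^0(R)\) of dimension \(n\leq g-4\). Then
\[\deg R\geq2n-a+\psi(n-a).\]
\end{lem}
\begin{proof}
If \(n=a\), then \(R^\vee\) is a subsheaf of \(U^\vee\otimes\O_C\) of colength \(\deg R\). As it has no sections, \(\deg R\geq a\).

Suppose that \(a=1\) and \(t=n-1\geq1\). By \eqref{eq:beta}, it is enough to check that \(\lceil\beta(t)\rceil\geq t+1+\psi(t)\). This holds for \(t=1\). For \(2\leq t\leq g-5\), we have \(4t\geq3t+1\), and the other three terms defining \(\beta\) exceed \((g+t+1)/2\) by
\[t-2,\qquad\frac{g+t-11}6,\qquad\frac{g-5-t}4.\]
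These are nonnegative unless \((g,t)=(8,2)\), in which case \(\lceil\beta(t)\rceil=6\) suffices.

Finally, let \(n>a\geq2\). Some nonzero section in \(U\) vanishes at a point, and so spans a line subbundle \(B\) of positive degree. The hypotheses hold for \(B\) with the space \(U\cap H^0(B)\), and for \(R/B\) with the image of \(U\). Since \(\psi\) is concave and \(\psi(0)=0\), it is subadditive. The lemma follows by induction on \(a\).
\end{proof}

In what follows, \(x_1,\dots,x_5\) denote the points of \(C\) over a general point \(z\in\pp^1\).

\begin{lem}\label{lem:span}
Let \(\sG\) be a vector bundle on \(\pp^1\) and \(J\subset f^*\sG^\vee\) a line subbundle. Suppose that the lines \(J_{x_1},\dots,J_{x_5}\) span an \(m\)-dimensional subspace of \(\sG_z^\vee\). Then \(\sG\) has a quotient bundle \(W\) of rank \(m\) such that \(J\subset f^*W^\vee\) and
\[\deg J\leq-5\mu(W)-\frac{(m-1)(g+m)}m.\]
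\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:BN}(1) to the image \(W\) of \(\sG\to f_*(J^\vee)\).
\end{proof}

\section{The pentagonal specialization}\label{sec:spec}

\subsection{The scroll}
Let \(\sE\) be the kernel of the trace map \(f_*K\to\O(-2)\). It has rank \(4\) and degree \(g-4\), and \(f_*\O_C\simeq\O\oplus\sE^\vee(-2)\). Since \(h^1(\sE^\vee(-2))=g\), Theorem~\ref{thm:HBN} for \(B=\O_C\) gives \(h^1(\End\sE)=0\). Thus \(\sE\) is \defi{balanced}: the degrees of its summands differ by at most \(1\). As \(g\geq8\), they are all positive. So \(X=\operatorname{Proj}\operatorname{Sym}\sE\) is a smooth scroll in \(\pp^{g-1}\) containing \(C\), and each fiber of \(f\) spans the corresponding fiber \(\pp^3\) of \(X\).

Put \(L=K\otimes A^{-1}\). This line bundle is globally generated of degree \(2g-7\), and \(H^0(L)=H^0(\sE(-1))\) has dimension \(g-4\). Let \(M\) be the kernel of \(H^0(L)\otimes\O_C\to L\), and put
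\[T=N_{C/X}\otimes K^{-1}\subset N.\]
The kernel of the evaluation map \(H^0(K)\otimes\O_{\pp^1}\to\sE\) is \(H^0(L)\otimes\O(-1)\). In other words, a hyperplane containing a fiber of \(X\) is given by the equation of that fiber times a section \(\ell\in H^0(\sE(-1))\). It is tangent to \(X\) at a point of the fiber exactly when \(\ell\) vanishes there. Therefore \(N_X^\vee|_C\otimes K\simeq M\otimes A^{-1}\), and the Euler sequence gives a commutative diagram with exact rows
\begin{equation}\label{eq:diagram}
\begin{tikzcd}
0\arrow[r]&f^*\sE^\vee\arrow[r]\arrow[d]&H^0(K)^\vee\otimes\O_C\arrow[r]\arrow[d]&H^0(L)^\vee\otimes A\arrow[r]\arrow[d]&0\\
0\arrow[r]&T\arrow[r]&N\arrow[r]&M^\vee\otimes A\arrow[r]&0.
\end{tikzcd}
\end{equation}
In particular, \(T\) has rank \(3\) and degree \(26-g\).

\subsection{The Pfaffians}
We use the structure theorem for covers of degree \(5\), due to Schreyer \cite{Schreyer} and Casnati \cite[Theorem 3.8]{Casnati}; see \cite[\S3]{LVW} for arbitrary characteristic. It provides a bundle \(\sF\) on \(\pp^1\) of rank \(5\) and degree \(2g-12\), and a section
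\[\eta\in H^0(\sH),\qquad\sH=\wedge^2\sF\otimes\sE(6-g),\]
whose five \(4\times4\) Pfaffians generate the ideal of \(C\) in \(X\). Conversely, any triple \((\sE,\sF,\eta)\) whose Pfaffian scheme is finite over \(\pp^1\) defines a Gorenstein cover of degree \(5\) with these associated bundles. Both constructions work in families.

At \(z\in\pp^1\), we trivialize the twist and view \(\eta\) as a linear map \(\eta_z\colon\sE_z^\vee\to\wedge^2\sF_z\). The fiber \(f^{-1}(z)\subset\pp^3\) is the locus where \(\eta_z\) takes decomposable values.

\begin{lem}\label{lem:fiber}
For every \(z\in\pp^1\), the image of \(\eta_z\) is contained neither in \(\wedge^2H\) for a hyperplane \(H\subset\sF_z\), nor in \(\Lambda\wedge\sF_z\) for a \(2\)-dimensional subspace \(\Lambda\subset\sF_z\).
\end{lem}
\begin{proof}
Decomposability is defined by one quadric in \(\wedge^2H\), and by the maximal minors of a \(2\times3\) matrix in \(\Lambda\wedge\sF_z\). In either case the nonempty scheme \(f^{-1}(z)\) would have codimension at most \(2\) in \(\pp^3\).
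\end{proof}

The restriction \(\eta|_C\) vanishes nowhere, since at a zero all five Pfaffians would be singular. It therefore determines a rank \(2\) subbundle \(P\subset f^*\sF\) and trivializes \(\det P\otimes K\otimes A^{6-g}\). Thus
\[\deg P=3g-28.\]
The derivative of the vector of Pfaffians at a bivector \(\omega\) is \(\theta\mapsto\theta\wedge\omega\), with values in \(\wedge^4\sF_z\simeq\sF_z^\vee\). If \(\omega\) spans \(\wedge^2P_x\), then the image of this map is \(P_x^\perp\). As the Pfaffians generate the ideal of \(C\), their derivatives identify
\begin{equation}\label{eq:T}
T=P^\perp\otimes K\subset f^*\sF^\vee\otimes K.
\end{equation}

Over a general point \(z\), write \(P_i=P_{x_i}\) and \(\omega_i=\eta(x_i)\in\wedge^2P_i\). The \(\omega_i\) span the image of \(\eta_z\), so Lemma~\ref{lem:fiber} gives:
\begin{enumerate}
\item[(a)] No hyperplane of \(\sF_z\) contains all the \(P_i\).
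\item[(b)] No \(2\)-dimensional subspace of \(\sF_z\) meets every \(P_i\) nontrivially.
\end{enumerate}

\begin{lem}\label{lem:push}
There is an exact sequence
\begin{equation}\label{eq:push}
0\to(\wedge^2\sF)(6-g)\xrightarrow{\ \alpha\ }f_*T\xrightarrow{\ \tau\ }\sF^\vee(-2)\to0,
\end{equation}
where \(\alpha(\theta)=\theta\wedge\eta|_C\), and \(\tau\) is induced by \eqref{eq:T} and the trace. The map \(\sE^\vee\to f_*T\) given by \eqref{eq:diagram} is \(\alpha\circ\eta\).
\end{lem}
\begin{proof}
The last statement is the chain rule. We have \(\tau\alpha=0\), since the coefficients of \(\eta\) lie in the kernel \(\sE\) of the trace.

Suppose that \(\theta\neq0\) lies in the kernel of \(\alpha\) on the fiber at some point \(z\). Since \(\sE\) is a subbundle of \(f_*K\), we have \(\theta\wedge\omega=0\) for all \(\omega\) in the image of \(\eta_z\). If \(\theta\) has rank \(2\), with support \(\Lambda\), this forces \(\omega\in\Lambda\wedge\sF_z\). If \(\theta\) has rank \(4\), with support \(H\), it forces \(\omega\in\wedge^2H\), because wedging with \(\theta\) is injective on \(H\). Both contradict Lemma~\ref{lem:fiber}.

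The cokernel of \(\alpha\) is thus locally free of rank \(5\). Its degree is \((14-4g)-(12-2g)=2-2g\), which is the degree of \(\sF^\vee(-2)\). At a general point, \(\tau\) is the sum map \(\bigoplus P_i^\perp\to\sF_z^\vee\). This is surjective, since \(\bigcap P_i=0\) by (b). Hence \(\tau\) maps the cokernel of \(\alpha\) isomorphically onto \(\sF^\vee(-2)\).
\end{proof}

\begin{lem}\label{lem:isotropic}
Let \(W\) be a rank \(2\) quotient bundle of \(\sF\) such that \(P\to f^*W\) is not generically surjective. Then \(\deg W\geq g-6\).
\end{lem}
\begin{proof}
Put \(w=\deg W\), and let \(W'\) be the kernel of \(\sF\to W\). By (a), the map \(P\to f^*W\) has rank exactly \(1\). Let \(J'\subset f^*W'\) be its kernel, and \(J\subset f^*W\) the saturation of its image. The lines \(J_{x_i}\) span \(W_z\) by (a), and the lines \(J'_{x_i}\) span \(W'_z\) by (b). Lemma~\ref{lem:span}, applied to the duals of \(W\) and \(W'\), gives
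\[3g-28=\deg P\leq\deg J+\deg J'\leq\frac{5w-(g+2)}2+\frac{5(2g-12-w)-2(g+3)}3.\]
This simplifies to \(w\geq g-6\).
\end{proof}

The next statement is known in characteristic \(0\); see \cite{Wahl,Bopp,BP}. The preceding lemma gives a short proof in all characteristics.

\begin{prop}\label{prop:balanced}
The bundle \(\sF\) is balanced, and \(\eta\) may be taken general in \(H^0(\sH)\).
\end{prop}
\begin{proof}
Write \(\sE=\bigoplus\O(e_l)\) and \(\sF=\bigoplus\O(b_i)\), with degrees in increasing order. Suppose that \(H^1(\sH)\neq0\), so that \(b_1+b_2+e_1+6-g\leq-2\). Since \(\sE\) is balanced, \(\sE(b_1+b_2+6-g)\) has no sections, and the corresponding entry of \(\eta\) is zero. Lemma~\ref{lem:isotropic} then applies to \(W=\O(b_1)\oplus\O(b_2)\). It gives \(b_1+b_2\geq g-6\), whence \(e_1\leq-2\), a contradiction.

So \(H^1(\sH)=0\), and \(\eta\) extends along a deformation of \(\sF\) to the balanced bundle. The nearby Pfaffian schemes are again smooth covers. As \(f\) is general, \(\sF\) was already balanced. For these \(\sE\) and \(\sF\), the sections defining smooth covers form an open subset of \(H^0(\sH)\) that dominates the Hurwitz space.
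\end{proof}

Write \(2g-12=5b+j\) with \(0\leq j\leq4\), so that \(\sF=\O(b)^{\oplus(5-j)}\oplus\O(b+1)^{\oplus j}\). Let \(\sigma\) be the sum of the four smallest degrees of summands of \(\wedge^2\sF\). For \(j=0,1,2,3,4\), we have \(\sigma-8b=0,0,1,3,4\). Checking the five values of \(j\), we find
\begin{equation}\label{eq:degrees}
5(b_1+b_2)\geq4g-30,\qquad5(b_1+b_2+b_3)\geq6g-42,\qquad5\sigma\geq16g-108.
\end{equation}

\section{Subbundles that meet \(T\)}\label{sec:meet}

In this section, we bound the degrees of subbundles of \(T\), and deduce a bound for \(\ex(Q)\) when \(G\cap T\neq0\).

\begin{lem}\label{lem:rank1}
If \(G'\subset T\) is a line subbundle, then \(\ex(T/G')\geq4-g/3\). If moreover \(g\leq11\), then \(\ex(T/G')\geq2\).
\end{lem}
\begin{proof}
Note that \(\ex(T/G')=14-g-\deg G'\). Apply Lemma~\ref{lem:span} to \(J=G'\otimes K^{-1}\subset P^\perp\subset f^*\sF^\vee\). By (a), we have \(m\geq2\).

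If \(m=2\), then \(J\subset f^*W^\vee\) annihilates the image of \(P\). So \(\deg W\geq g-6\) by Lemma~\ref{lem:isotropic}, and
\[\deg G'\leq2g-2-\frac{5(g-6)+g+2}2=12-g.\]
This gives \(\ex(T/G')\geq2\), which implies both claims.

If \(m\geq3\), then \(\mu(W)\geq(b_1+b_2+b_3)/3\). Since \((m-1)(g+m)/m\) increases with \(m\),
\[\deg G'\leq\frac{4g-12-5(b_1+b_2+b_3)}3.\]
By \eqref{eq:degrees}, this is at most \(10-2g/3\), which is the first claim. For \(g=8,9,10,11\) we have \(b_1+b_2+b_3=2,3,4,6\), so \(\deg G'\leq3,3,2,0\). In each case \(\deg G'\leq12-g\).
\end{proof}

\begin{lem}\label{lem:rank2}
If \(G'\subset T\) is a subbundle of rank \(2\), then \(\ex(T/G')\geq-g/4\). If \(g=8\), the inequality is strict.
\end{lem}
\begin{proof}
Here \(\ex(T/G')=20-g-\deg G'\). Apply Lemma~\ref{lem:span} to \(J=\det G'\otimes K^{-2}\subset f^*(\wedge^2\sF)^\vee\). We claim that \(m\geq4\).

Choose \(v_i\in\sF_z\smallsetminus P_i\) with \(G'_{x_i}=(P_i+\langle v_i\rangle)^\perp\). Then \(J_{x_i}\) is spanned by the functional \(\theta\mapsto\theta\wedge\omega_i\wedge v_i\). A linear relation \((c_i)\) among these five functionals says that \((c_iv_i)\), viewed as a functional on \(\bigoplus P_i^\perp\), vanishes on the image of \(\alpha\). By \eqref{eq:push}, there is then a unique \(v\in\sF_z\) with \(v\equiv c_iv_i\bmod P_i\) for all \(i\). So the space of relations embeds in \(\bigcap(P_i+\langle v_i\rangle)\). A \(2\)-dimensional subspace of this intersection would meet every \(P_i\), contrary to (b). This proves the claim.

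It follows that \(\mu(W)\geq\sigma/4\), and \eqref{eq:degrees} gives
\[\deg G'\leq4g-4-\frac{5\sigma+3(g+4)}4\leq20-\frac{3g}4,\]
as required.

Suppose that \(g=8\) and equality holds. Then \(\sF=\O\oplus H\) with \(H=\O(1)^{\oplus4}\), and \(W\) is a quotient of \(\wedge^2\sF=\O(1)^{\oplus4}\oplus\O(2)^{\oplus6}\) of rank \(4\) and degree \(4\). Thus \(W=\wedge^2\sF/\wedge^2H\), and \(J\) annihilates \(\wedge^2H\). This means that each \(G'_{x_i}\) contains \(H_z^\perp\). Hence \(P_i\subset H_z\) for all \(i\), contrary to (a).
\end{proof}

\begin{prop}\label{prop:meet}
Suppose that \(G'=G\cap T\) has rank \(\rho\geq1\). Then \(t=s-3+\rho\) satisfies \(0\leq t\leq g-5\), and
\[\ex(Q)\geq\ex(T/G')+\beta(t).\]
In particular, if \(s\geq2\), then
\[\ex(Q)\geq\phi(s):=\min\left\{4-\frac g3+\beta(s-2),\ -\frac g4+\beta(s-1)\right\}.\]
\end{prop}
\begin{proof}
The sheaf \(T/G'\) embeds in \(Q\), so \(G'\) is a subbundle of \(T\). By \eqref{eq:diagram}, the cokernel of \(T/G'\to Q\), modulo torsion, is \(Q'\otimes A\) for a quotient bundle \(Q'\) of \(M^\vee\) of rank \(t\). Therefore
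\[\ex(Q)\geq\ex(T/G')+\deg Q'-t.\]
Suppose that \(t\geq1\). As \(Q'\) is globally generated, \(t+1\) general sections give an exact sequence
\[0\to(Q')^\vee\to\O_C^{\oplus(t+1)}\to\det Q'\to0.\]
Since \(H^0((Q')^\vee)\subset H^0(M)=0\), we get \(h^0(\det Q')\geq t+1\). Thus \(\deg Q'-t\geq\beta(t)\) by \eqref{eq:beta}. The last statement follows from Lemmas~\ref{lem:rank1} and~\ref{lem:rank2}, and for \(\rho=3\) from the monotonicity of \(\beta\).
\end{proof}

\section{Subbundles that miss \(T\)}\label{sec:miss}

If \(G\cap T=0\), then \(G\) is a subsheaf of \(M^\vee\otimes A\) that lifts to \(N\). To limit such subsheaves, we study the map
\[\partial\colon H^0(L)^\vee\to H^0(M^\vee)\to H^1(T\otimes A^{-1})\]
obtained from \eqref{eq:diagram} by twisting with \(A^{-1}\). Its injectivity is closely related to the surjectivity of Gaussian maps, which is studied for general \(k\)-gonal curves in \cite{CL}.

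\begin{lem}\label{lem:obstruction}
The map \(\partial\) is injective. If \(g=8\), its image is the kernel of the map \(H^1(T\otimes A^{-1})\to H^1(\sF^\vee(-3))\) induced by \(\tau\).
\end{lem}
\begin{proof}
The top row of \eqref{eq:diagram} is pulled back from \(\pp^1\), where its twist by \(\O(-1)\) gives an isomorphism \(H^0(L)^\vee\simeq H^1(\sE^\vee(-1))\). By Lemma~\ref{lem:push}, this identifies \(\partial\) with the composition
\[H^1(\sE^\vee(-1))\xrightarrow{\ \eta\ }H^1\bigl((\wedge^2\sF)(5-g)\bigr)\xrightarrow{\ \alpha\ }H^1\bigl((f_*T)(-1)\bigr).\]
The second map is injective by \eqref{eq:push}, since \(H^0(\sF^\vee(-3))=0\). When \(g=8\), the source and target of the first map both have dimension \(4\). So it suffices to show that the first map is injective.

Write \((\wedge^2\sF)^\vee(g-6)=\bigoplus_{a=1}^{10}\O(u_a)\), so that \(\sum u_a=2g-12\). By Serre duality, we must show that
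\[\bigoplus_{a=1}^{10}H^0(\O(u_a-1))\longrightarrow\bigoplus_{l=1}^4H^0(\O(e_l-1))\]
is surjective. By Proposition~\ref{prop:balanced}, this map is given by a general matrix of binary forms of degrees \(e_l-u_a\), so one surjective example is enough. If \(0<u_a\leq e_l\), a monomial entry maps \(H^0(\O(u_a-1))\) onto the span of any chosen \(u_a\) consecutive monomials of degree \(e_l-1\). It therefore suffices to find disjoint sets of indices \(I_1,\dots,I_4\) such that
\[0<u_a\leq e_l\ \text{ for }a\in I_l,\qquad\text{and}\qquad\sum_{a\in I_l}u_a\geq e_l.\]

Let \(u=\max u_a\). By \eqref{eq:degrees}, we have \(u\leq\lfloor g/5\rfloor\). This is at most \(e_1=\lfloor g/4\rfloor-1\) unless \(g\in\{10,11,15\}\). Outside these cases, fill the sets one after another, stopping as soon as the sum reaches \(e_l\). This uses a total of at most \(\sum_l(e_l+u-1)\leq2g-12\), so the indices do not run out. In the remaining cases the sets can be read off from the following table, where exponents denote multiplicities.
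\[\begin{array}{c|c|c}
g&(u_a)&(e_l)\\\hline
10&(2,1^6,0^3)&(1,1,2,2)\\
11&(1^{10})&(1,2,2,2)\\
15&(3,2^6,1^3)&(2,3,3,3)
\end{array}\]
For \(g=10,11\) use only the \(1\)'s, and for \(g=15\) use \(2\), \(2+1\), \(2+1\), \(2+1\).
\end{proof}

\begin{prop}\label{prop:miss}
If \(G\cap T=0\), then \(s\geq3\) and
\[\ex(Q)\geq\min\left\{2s-2,\ 6+\frac r2\right\}.\]
\end{prop}
\begin{proof}
Since \(T\) embeds in \(Q\), we have \(s\geq3\). The bundle \(G\otimes A^{-1}\) maps isomorphically onto a subsheaf of \(M^\vee\). Let \(S\subset H^0(L)^\vee\otimes\O_C\) be the preimage of this subsheaf, so that
\[0\to L^{-1}\to S\to G\otimes A^{-1}\to0.\]
A section of \(S\) is a vector \(\lambda\in H^0(L)^\vee\) whose image in \(H^0(M^\vee)\) lifts to \(H^0(N\otimes A^{-1})\). Then \(\partial\lambda=0\). So \(H^0(S)=0\) by Lemma~\ref{lem:obstruction}.

The space \(H^0(L)\) generically generates \(S^\vee\). It injects into \(H^0(S^\vee)\), as one sees by composing with \(S^\vee\to L\). We may thus apply Lemma~\ref{lem:clifford} to \(S^\vee\), with \(n=g-4\) and \(a=r+1\). This gives
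\[2g-7-(\deg G-5r)=\deg S^\vee\geq2(g-4)-(r+1)+\psi(s-3).\]
Equivalently, \(\ex(G)\leq2-\psi(s-3)\). Hence \(\ex(Q)\geq4+\psi(s-3)\), which is the stated bound.
\end{proof}

Lemma~\ref{lem:obstruction} also rules out the one borderline case left by \S\ref{sec:meet}.

\begin{lem}\label{lem:eight}
If \(g=8\), \(s=2\), and \(G'=G\cap T\) has rank \(1\), then \(\ex(Q)\geq3\).
\end{lem}
\begin{proof}
The map \(T\to Q\) is generically surjective, so \(H^1(T\otimes A^{-1})\to H^1(Q\otimes A^{-1})\) is surjective. It kills the image of \(H^1(G'\otimes A^{-1})\). Since it factors through \(H^1(N\otimes A^{-1})\), it also kills the image of \(\partial\). By Lemma~\ref{lem:obstruction}, \(H^1(Q\otimes A^{-1})\) is therefore a quotient of \(H^1(\sG)\), where \(\sG\) is the cokernel of
\[\tau\colon(f_*G')(-1)\to\sF^\vee(-3)=\O(-3)\oplus\O(-4)^{\oplus4}.\]
By (a), the lines \(G'_{x_i}\subset P_i^\perp\) span a space of dimension at least \(2\). So \(\sG\) has rank at most \(3\), and its line bundle summands have degree at least \(-4\). Thus \(h^1(\sG)\leq9\). On the other hand, Riemann--Roch gives \(h^1(Q\otimes A^{-1})\geq24-\deg Q\). Hence \(\deg Q\geq15\).
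\end{proof}

\section{Completing the proofs}\label{sec:proofs}

We first combine the bounds of the last two sections. Put
\[c=\frac{2g-60}{5g-12}.\]
For \(g\geq18\) we have \(c>\frac25-\frac{13}g\), and so
\begin{equation}\label{eq:c}
c+\frac6{g-2}>\frac25-\frac7g>0.
\end{equation}
The function \(\phi\) of Proposition~\ref{prop:meet} is concave. Since \(\beta\) is increasing and \(\beta(g-5)=g-2\), it satisfies
\begin{equation}\label{eq:end}
\phi(g-2)\geq6\qquad\text{for }g\geq12.
\end{equation}

\begin{prop}\label{prop:large}
Let \(C\) be a general \(k\)-gonal curve with \(k\geq5\) and \(g\geq18\). If \(s\geq g/6\), then \(\ex(Q)\geq6+cr\).
\end{prop}
\begin{proof}
By Lemma~\ref{lem:specialize}, we may assume that \(k=5\). As a function of \(s\), the quantity \(6+cr=6+c(g-2-s)\) is linear. It equals \(g/3-4\) at \(s=g/6\), and \(6\) at \(s=g-2\). The lower bounds in Propositions~\ref{prop:meet} and~\ref{prop:miss} are concave in \(s\), so it is enough to compare at these two points.

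We have \(\beta(g/6-2)=2g/3-8\) and \(\beta(g/6-1)=2g/3-4\), so \(\phi(g/6)=g/3-4\). Together with \eqref{eq:end}, this settles the case \(G\cap T\neq0\). For the other case, \(2s-2\) is at least \(6+cr\) at both points, and \(c<\frac12\).
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:gonal}(1)}
By Remark~\ref{rem:low} and Lemma~\ref{lem:specialize}, it suffices to treat \(k=5\). A general pentagonal curve of genus \(7\) is a general curve, so that case is \cite[Corollary 1.2]{CLV}. Let \(g\geq8\). By \eqref{eq:gap}, we must show that
\begin{equation}\label{eq:goal}
\ex(Q)>\frac{6s}{g-2}.
\end{equation}
The right side is at most \(s\), with equality only for \(g=8\). If \(G\cap T=0\), then \eqref{eq:goal} follows from Proposition~\ref{prop:miss}, since \(2s-2>s\) and the right side is less than \(6\). So assume that \(G\cap T\) has rank \(\rho\geq1\).

\medskip\noindent
\textbf{\boldmath Case 1: \(s\leq g/6\).}
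Lemma~\ref{lem:det} and \eqref{eq:beta} give \(\ex(Q)\geq\beta(2s)-4s\). For \(s=1\), this is at least \(4/3\). For \(s\geq2\), the inequality \(g\geq6s\) gives
\[\beta(2s)-4s\geq\min\left\{4s,\ 2s-\frac32,\ \frac{4s-4}3,\ s-\frac34\right\}>1.\]
As \(\ex(Q)\) is an integer, \(\ex(Q)\geq2>\frac g{g-2}\geq\frac{6s}{g-2}\).

\medskip\noindent
\textbf{\boldmath Case 2: \(s>g/6\) and \(g\geq12\).}
For \(g\geq18\), use Proposition~\ref{prop:large}, \eqref{eq:gap} and \eqref{eq:c}. For \(12\leq g\leq17\), we have \(s\geq3\) and \(\beta(2)\geq15/2\), so \(\phi(3)>2>\frac{18}{g-2}\). By \eqref{eq:end} and concavity, \(\phi(s)>\frac{6s}{g-2}\) for \(3\leq s<g-2\). Now apply Proposition~\ref{prop:meet}.

\medskip\noindent
\textbf{\boldmath Case 3: \(s\geq2\) and \(8\leq g\leq11\).}
We use the first inequality of Proposition~\ref{prop:meet} together with \eqref{eq:cliff}.
\begin{itemize}
\item If \(\rho=3\), then \(\ex(Q)\geq s+3\).
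\item If \(\rho=2\), then Lemma~\ref{lem:rank2} gives \(\ex(T/G')\geq-2\), strictly if \(g=8\). So \(\ex(Q)\geq s\), strictly if \(g=8\).
\item If \(\rho=1\) and \(s\geq3\), then Lemma~\ref{lem:rank1} gives \(\ex(Q)\geq s+3\).
\item If \(\rho=1\) and \(s=2\), then Lemma~\ref{lem:rank1} gives \(\ex(Q)\geq2=s\). For \(g=8\), the inequality is strict by Lemma~\ref{lem:eight}.
\end{itemize}
This proves \eqref{eq:goal} in all cases. \qed

\subsection*{Proof of Theorem~\ref{thm:gap}}
Let \(C\) be general. We have just shown that \(\delta(C)>0\), which is all that is asserted for \(g\leq17\). Let \(g\geq18\). By \eqref{eq:gap} and \eqref{eq:c}, it suffices to prove that \(\ex(Q)\geq6+cr\) for every \(Q\). By Proposition~\ref{prop:large}, we may assume that \(1\leq s\leq g/6\).

Lemma~\ref{lem:det} and the Brill--Noether theorem (see \cite{Oss} for arbitrary characteristic) give \((2s+1)(g-\deg Q+2s)\leq g\). That is,
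\[\ex(Q)\geq g-4s-\frac g{2s+1}.\]
The right side is concave in \(s\), so we again compare with \(6+cr\) at the endpoints. At \(s=g/6\), it exceeds \(g/3-3\), while \(6+cr=g/3-4\). At \(s=1\), it equals \(2g/3-4\), while \(6+c(g-3)\) is at most \(6\) if \(g\leq30\), and at most \(2g/5-6\) if \(g\geq30\). This proves the lower bound.

Now let \(C\) be any canonical curve of genus \(g\geq24\). By the existence theorem for special divisors \cite{KL}, it carries a line bundle \(B\) of degree \(d=g+5-\lfloor g/6\rfloor\) with \(h^0(B)\geq6\). Then \(h^0(B\boxtimes K)\geq6g\), whereas
\[h^0\bigl((B\boxtimes K)|_{2\Delta}\bigr)\leq h^0(B\otimes K)+h^0(B\otimes K^2)=2d+4g-4<6g.\]
By \eqref{eq:diag}, there is a nonzero map \(N\to B\). Its image \(Q\) is a line bundle with \(\ex(Q)\leq d-6\leq(5g-1)/6\). So \eqref{eq:gap} gives \(\delta(C)<\frac{5g-1}{6(g-3)}<\frac56+\frac3g\). \qed

\subsection*{Proof of Theorem~\ref{thm:gonal}(2)}
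Here \(g\geq7k\geq35\). We claim that
\begin{equation}\label{eq:sharp}
\ex(Q)\geq6+\frac{2k-12}{g-3}\,r,
\end{equation}
with equality if and only if \(Q\simeq A^2\).

For \(s\geq g/6\), the inequality is strict by Proposition~\ref{prop:large}, because \(c>\frac{2g/7-12}{g-3}\). Let \(s\leq g/6\). Since \(\ex(Q)\) is an integer, \eqref{eq:sharp} holds strictly as soon as
\begin{equation}\label{eq:enough}
\ex(Q)>\max\{5,\ 2k-6\}.
\end{equation}
By Lemma~\ref{lem:det}, we may apply Lemma~\ref{lem:BN}(2) to \(\det Q\) with \(n=2s+1\). In the first alternative, \(\ex(Q)\geq g-4s\geq g/3\), and \eqref{eq:enough} holds. Otherwise, we obtain a subsheaf of \(f_*\det Q\) of some rank \(m\leq\min\{2s+1,k-1\}\).

If \(m=1\), there is a nonzero map \(A^{2s}\to\det Q\), so \(\ex(Q)\geq(2k-6)s\). For \(s\geq2\), this gives \eqref{eq:enough}. For \(s=1\), it gives \eqref{eq:sharp}, with equality exactly when \(Q\simeq A^2\).

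If \(m\geq2\), then Lemma~\ref{lem:BN}(1) gives
\[\ex(Q)\geq g-4s-\frac gm+\frac{(k-m)(2s+1-m)}m.\]
The right side is linear in \(s\), which lies between \((m-1)/2\) and \(g/6\). At the left endpoint it equals \(g-g/m-2(m-1)\). This is concave in \(m\in[2,k]\), and is at least \(g/2-2\) at both ends. At the right endpoint it is at least
\[\frac g3\cdot\frac{k-3}{k-1}-\frac{k-2}{k-1},\qquad\frac g3\cdot\frac{k-3}{k-2}-2,\qquad\text{or}\qquad\frac g3-3,\]
according as \(k-m\) is \(1\), \(2\), or at least \(3\). Since \(g\geq7k\) and \(k\geq5\), all these values are at least \(\frac73(k-3)+\frac5{12}\). This gives \eqref{eq:enough} and proves the claim.

It remains to produce a surjection \(N\to A^2\). Let \(y_0,y_1\) be the sections of \(A\) defining \(f\). Choose a nonzero \(\omega\in H^0(K\otimes A^{-2})\), which exists by Riemann--Roch. The section
\[(y_0\boxtimes y_1-y_1\boxtimes y_0)^2\cdot(1\boxtimes\omega)\]
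of \(A^2\boxtimes K\) vanishes on \(2\Delta\), so by \eqref{eq:diag} it defines a nonzero map \(N\to A^2\). By \eqref{eq:sharp}, the image has degree at least \(2k\), so the map is surjective. The formula for \(\delta(C)\) now follows from \eqref{eq:gap}. \qed

\end{document}
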